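\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cay}{\operatorname{Cay}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Non-rational Growth Series for Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be an orientable surface of genus $g$ with $n$ punctures, where $3g-3+n\geq 2$. We show that the mapping class group of $\Sigma$ has a finite symmetric generating set whose growth series is not rational, and not even D-finite. This gives a negative answer to Farb's question of whether the growth is rational for every generating set. The same conclusion holds for $F_2\times\Z$, non-abelian braid groups, Thompson's group $F$ and, when $m\geq4$, for $\mathrm{SL}_m(\Z)$ and $\mathrm{Out}(F_m)$. In the other direction, a group which is hyperbolic relative to virtually abelian subgroups has rational growth for every finite generating set. As an application, an Artin, Coxeter or compact special group has rational growth for every finite generating set if and only if it does not contain $F_2\times\Z$.
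\end{abstract}

\maketitle

\section{Introduction}

Counting the elements in the balls of a Cayley graph is one of the oldest ways of measuring a finitely generated group. The rough size of these numbers is a property of the group. Whether they obey a linear recursion, or equivalently whether the growth series is a rational function, is a more delicate matter.

Cannon's method of cone types \cite{Cannon} shows that a hyperbolic group has rational growth for every finite generating set. Benson \cite{Benson} proved the same for virtually abelian groups, and Duchin and Shapiro \cite{DS} for the integer Heisenberg group. Following the latter, we call such groups \emph{pan-rational}. Stoll \cite{Stoll} discovered that the generating set can matter: the five-dimensional Heisenberg group has a rational growth series for one generating set and a transcendental one for another. Many groups of non-positive curvature are known to have rational growth for well chosen generators. They include Coxeter groups, right-angled Artin groups, braid groups \cite{Charney}, and groups hyperbolic relative to virtually abelian subgroups \cite{NS,AC}.

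Eike and Zalloum \cite{EZ} found a part of Cannon's theorem that survives in every Cayley graph: the geodesics all of whose subsegments are $D$-contracting form a regular language. Cordes, Russell, Spriano and Zalloum \cite{CRSZ} adapted this to Morse geodesics. They deduced that a convex cocompact subgroup of a mapping class group has rational growth with respect to every finite generating set of the ambient group.

The mapping class group itself is automatic \cite{Mosher}. Farb \cite[Question 3.13]{Farb} asked whether it has rational growth for some generating set, and whether it has rational growth for every generating set. We settle the second question for all orientable surfaces of finite type. Recall that a power series is \emph{D-finite} if it satisfies a non-trivial linear differential equation with polynomial coefficients. Rational and algebraic series are D-finite.

\begin{theorem}\label{thm: mcg}
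Let $\Sigma$ be an orientable surface of genus $g$ with $n$ punctures, and let $G$ be a finite index subgroup of $\Mod(\Sigma)$. If $3g-3+n\geq2$, then $G$ has a finite symmetric generating set whose growth series is not D-finite.
\end{theorem}

For the remaining surfaces $G$ is virtually free, hence pan-rational by Cannon's theorem. Theorem \ref{thm: mcg} comes from a general criterion. Roughly, we call $t\in G$ \emph{dominant} if it commutes with a free monoid of rank two and, for some length function on $G$, multiplying a high power of $t$ by an element of that monoid has almost no effect on its length (Definition \ref{def: dominant}).

\begin{theorem}\label{thm: criterion}
If a finitely generated group has a dominant element, then each of its finite generating sets is contained in a finite symmetric generating set whose growth series is not D-finite.
\end{theorem}

\begin{corollary}\label{cor: examples}
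Each of the following groups has a finite symmetric generating set whose growth series is not D-finite: $F_2\times\Z$; Thompson's group $F$; the braid group $B_m$ for $m\geq3$; $\mathrm{Sp}_{2m}(\Z)$ for $m\geq 2$; and $\mathrm{SL}_m(\Z)$, $\mathrm{Aut}(F_m)$, $\mathrm{Out}(F_m)$ for $m\geq4$.
\end{corollary}

So Stoll's phenomenon already occurs in $F_2\times\Z$ and in the trefoil group $B_3$. We know of no earlier example of an automatic or CAT(0) group with a non-rational growth series. Our next theorem shows that isolated flats never produce one. It contains the theorems of Cannon and Benson, and it removes the restriction on the generating set from the rationality results of Neumann--Shapiro \cite{NS} and Antol\'in--Ciobanu \cite{AC} for these groups.

\begin{theorem}\label{thm: rel hyp}
A finitely generated group which is hyperbolic relative to finitely many virtually abelian subgroups is pan-rational. In particular, this holds for the fundamental group of every finite volume real hyperbolic manifold.
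\end{theorem}

Together, the two theorems decide pan-rationality in three large families.

\begin{corollary}\label{cor: classification}
Let $G$ be a finitely generated Artin group, a finitely generated Coxeter group, or the fundamental group of a compact special cube complex. If $G$ does not contain $F_2\times\Z$, then it is pan-rational. If it does, then one of its growth series is not D-finite.
\end{corollary}

Our proofs resemble that of \cite{EZ} in that they single out a family of geodesics by a metric condition, and control that family with a finite amount of data while knowing nothing about the other geodesics. For Theorem \ref{thm: criterion}, the family consists of words along which the length function increases at full speed. We arrange for these words to be spelled by the edges of a prescribed finite state automaton, and for the rest of the group to cancel between two generating sets. For Theorem \ref{thm: rel hyp}, we run the cone type induction of \cite{Cannon,EZ} at those points of a geodesic where it behaves hyperbolically.

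Two more ideas are borrowed. Hiding an automaton in the difference of two counting problems, so that one of them fails to be D-finite, is a device of Garrabrant and Pak \cite{GP}, who used it modulo $2$ for permutation patterns. Producing infinitely many poles from runs of a letter goes back to Flajolet \cite{Flajolet}. Our argument does not tell which of the two generating sets has the non-D-finite series. It says nothing about standard generating sets, and we do not address the first of Farb's two questions.

Here is an outline.

Section \ref{sec: dominant} defines dominant elements and gives two ways of finding them.

Section \ref{sec: main} contains the proofs of Theorem \ref{thm: criterion}, Theorem \ref{thm: mcg} and Corollary \ref{cor: examples}.

Section \ref{sec: rel hyp} contains the proofs of Theorem \ref{thm: rel hyp} and Corollary \ref{cor: classification}.

\section{Dominant elements}\label{sec: dominant}

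From now on $G$ is a finitely generated group, and generating sets are finite and symmetric. They may contain the identity, which does not affect the word metric. For subsets of $G$ we write $XY=\{xy\mid x\in X,\ y\in Y\}$, and $X^n$ is the $n$-fold product.

\begin{definition}[growth series]
For a generating set $S$, let $|g|$ be the word length of $g$ and let $B_S(n)=\{g \mid |g|\leq n\}$. The \emph{growth series} of $(G,S)$ is
\[f_S(z)=\sum_{n\geq0}|B_S(n)|\,z^n=\frac1{1-z}\sum_{g\in G}z^{|g|}.\]
\end{definition}

The D-finite series form an algebra containing all algebraic series \cite{Stanley}. We will recognize a series outside this algebra by the following standard fact.

\begin{lemma}\label{lem: poles}
If a convergent D-finite series extends to a meromorphic function on a connected open set $\Omega\ni0$, then the extension has finitely many poles.
\end{lemma}

\begin{proof}
By the identity theorem, the equation $p_rf^{(r)}+\dots+p_0f=0$, with $p_r\neq0$, holds throughout $\Omega$. At a pole of $f$ which is not a root of $p_r$, the first term would have a pole of higher order than all the others. So every pole is a root of $p_r$.
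\end{proof}

\begin{definition}[length function]
A \emph{length function} on $G$ is a map $\|\cdot\|\colon G\to[0,\infty)$ with $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$ for all $g,h$. It need not be proper.
\end{definition}

\begin{definition}[dominant]\label{def: dominant}
An element $t\in G$ is \emph{dominant} if there are $a,b\in G$, a length function $\|\cdot\|$ and a constant $C\geq1$ with the following properties.
\begin{enumerate}
\item The elements $a,b$ commute with $t$ and freely generate a free monoid $M$.
\item If $w\in M$ has length $\ell(w)$ as a word in $a,b$, then
\[k-C\leq\|wt^k\|\leq k+C\qquad\text{for all integers }k\geq C\ell(w).\]
\end{enumerate}
\end{definition}

\begin{example}\label{ex: homomorphism}
Suppose that (1) holds and that a homomorphism $\chi\colon G\to\R$ has $\chi(t)=1$ and $\chi(a)=\chi(b)=0$. Then $t$ is dominant, with $\|g\|=|\chi(g)|$. This applies to a generator of the center of $F_2\times\Z$.
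\end{example}

\begin{lemma}\label{lem: basic}
Let $t$ be dominant, with monoid $M$.
\begin{enumerate}
\item The map $M\times\Z\to G$, $(w,k)\mapsto wt^k$, is injective.
\item Every finite index subgroup $H$ of $G$ has a dominant element.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $w=1$ in the definition shows that $t$ has infinite order. Suppose $wt^k=w't^{k'}$. Then $w$ and $w'$ are commuting elements of a free monoid, so $w=u^i$ and $w'=u^j$ for some $u\in M$, say with $i\geq j$. The word $u^{i-j}$ is a power of $t$. It therefore commutes with both $a$ and $b$, and must be empty. Hence $w=w'$ and $k=k'$.

For (2), pick $m\geq1$ with $t^m,a^m,b^m\in H$, and use these three elements with the length function $\frac1m\|\cdot\|$.
\end{proof}

The next two lemmas supply the other dominant elements that we need.

\begin{lemma}[matrices]\label{lem: matrices}
Let $t\in G$ commute with $a,b\in G$. Suppose that a homomorphism $\phi\colon G\to\mathrm{GL}_m(\R)$, $m\geq4$, satisfies
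\begin{gather*}
\phi(t)=\begin{pmatrix}2&1\\1&1\end{pmatrix}\oplus I_{m-2},\\
\phi(a)=I_2\oplus\begin{pmatrix}1&1\\0&1\end{pmatrix}\oplus I_{m-4},\qquad
\phi(b)=I_2\oplus\begin{pmatrix}1&0\\1&1\end{pmatrix}\oplus I_{m-4}.
\end{gather*}
Then $t$ is dominant.
\end{lemma}

\begin{proof}
The two unipotent blocks map the open positive quadrant to disjoint subsets of itself. So they freely generate a free monoid, and so do $a$ and $b$. Let $\lambda=(3+\sqrt5)/2$ and, using the Euclidean operator norm, put
\[\|g\|=\log_\lambda\max\{|\phi(g)|_{\rm op},\,|\phi(g)^{-1}|_{\rm op}\}.\]
This is a length function. Let $k\geq\ell(w)$. The first block of $\phi(wt^k)^{\pm1}$ has norm $\lambda^k$, and the second has norm at most $2^{\ell(w)}\leq\lambda^k$. Thus $\|wt^k\|=k$.
\end{proof}

\begin{lemma}[virtual homomorphisms]\label{lem: virtual}
Let $t\in G$ commute with a non-abelian free subgroup $F$. Suppose that there are a finite index subgroup $H$ and a homomorphism $\chi\colon H\to\R$ which is non-zero on some power of $t$ lying in $H$. Then a power of $t$ is dominant in $G$.
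\end{lemma}

\begin{proof}
After shrinking $H$ and passing to a power of $t$, we may assume that $H$ is normal, $t\in H$ and $\chi(t)\neq0$. Choose coset representatives $g_1=1,g_2,\dots,g_m$ and define $h\colon G\to\R$ by $h(\gamma g_i)=\chi(\gamma)$ for $\gamma\in H$. Since $h(\gamma x)=\chi(\gamma)+h(x)$, the difference $h(xg)-h(x)$ depends only on $g$ and the coset $Hx$. So
\[\|g\|=\max_{x\in G}|h(xg)-h(x)|\]
is finite, and it is a length function. For $g\in H$ it equals $\max_i|\chi(g_igg_i^{-1})|$. In particular $\|t\|>0$. The commutator subgroup of $F\cap H$ is free and non-abelian; let $a,b$ be two members of a basis. Then $\|wt^k\|=|k|\,\|t\|$ for all $w\in\langle a,b\rangle$, and it remains to divide the length function by $\|t\|$.
\end{proof}

\section{A dominant element forces a non-rational growth series}\label{sec: main}

We begin inside a free monoid. The sets $A^n$ can be complicated there because one word may have factorizations of very different lengths. A non-deterministic automaton lets us prescribe these lengths.

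\begin{definition}[cost in an automaton]
By an \emph{automaton} we mean a finite directed graph whose edges are labeled by non-empty words. Its vertices are called \emph{states}. Let $i,j$ be states and $w$ a non-empty word. The triple $(i,w,j)$ is \emph{readable} if the labels along some directed path from $i$ to $j$ spell $w$. Its \emph{cost} is the least number of edges in such a path.
\end{definition}

\begin{example}\label{ex: automaton}
Consider the automaton over $\{x,y\}$ with three states, named $0,1,3$, and seven edges:
\[0\xrightarrow{x}0,\quad 0\xrightarrow{y}0,\quad 0\xrightarrow{y}1,\quad 1\xrightarrow{xx}1,\quad 1\xrightarrow{y}3,\quad 3\xrightarrow{x}3,\quad 3\xrightarrow{y}3.\]
The triple $(0,w,3)$ is readable exactly when $w$ has a subword $yx^{2k}y$ with $k\geq0$. Its cost is the length of $w$ minus the largest such $k$. Every other readable triple is read by a unique path.
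\end{example}

\begin{proposition}\label{prop: monoid}
The free monoid on $a,b$ has a finite subset $A$ such that $\sum_{n\geq0}|A^n|z^n$ is not D-finite.
\end{proposition}

\begin{proof}
The words $x=aa$, $y=ab$, $p=b$ freely generate a free submonoid, and we work there. For states $i,j$ of Example \ref{ex: automaton} and a non-empty word $w=c_1\cdots c_r$ in $x,y$, put
\[[i,w,j]=p^{3-i}\,c_1\,p^3\,c_2\,p^3\cdots p^3\,c_r\,p^{j}.\]
Note that $[i,w,j][j,w',k]=[i,ww',k]$. Let $A$ consist of the identity and the seven elements $[i,w,j]$ given by the edges. Then $\sum|A^n|z^n=W(z)/(1-z)$, where $W$ counts the elements of the monoid generated by $A$ according to their least number of factors. We will show that $W$ is not D-finite.

\smallskip
\emph{Step 1: a formula for $W$.} Cut a non-empty sequence of edges into maximal directed paths. The corresponding product becomes
\begin{equation}\label{eq: normal form}
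[i_1,w_1,j_1]\cdots[i_m,w_m,j_m],
\end{equation}
where the triples are readable and $j_s\neq i_{s+1}$. The exponent of $p$ at the $s$-th cut is $3+j_s-i_{s+1}$. The six differences between distinct elements of $\{0,1,3\}$ are distinct and non-zero. Hence the element \eqref{eq: normal form} determines its sequence of triples, and its least number of factors is the sum of their costs.

Let $Z_{ij}$ be the sum of $z^{\text{cost}}$ over the readable triples $(i,w,j)$, and let $Z=(Z_{ij})$. Let $V_i$ be the contribution to $W$ of the elements \eqref{eq: normal form} with $i_1=i$. Removing the first triple gives
\[V_i=\sum_jZ_{ij}(W-V_j),\qquad W=1+\sum_iV_i.\]
Writing $\mathbf 1$ for the column of three ones, we get $V=W\,(I-(I+Z)^{-1})\mathbf 1$, and hence $1/W=\mathbf 1^T(I+Z)^{-1}\mathbf 1-2$. The matrix $Z$ is upper triangular, with
\[Z_{00}=Z_{33}=\frac{2z}{1-2z},\qquad Z_{11}=\frac z{1-z},\qquad Z_{01}=Z_{13}=\frac{z}{(1-2z)(1-z)}.\]
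Put $\Phi=Z_{03}$. Inverting $I+Z$ yields
\begin{equation}\label{eq: W}
\frac1W=1-7z+\frac{z^2}{1-z}-(1-2z)^2\,\Phi .
\end{equation}

\smallskip
\emph{Step 2: a formula for $\Phi$.} Let $\Theta_k$ count, by length, the words in $x,y$ which contain $y$ and have no subword $yx^{2j}y$ with $j\geq k$. Cutting after each $y$ shows that
\[\Theta_k=\frac{z}{(1-z)^2}\left(1-\frac z{1-z}+\frac{z^{2k+1}}{1-z^2}\right)^{-1}=\frac{z(1+z)}{(1-z)\,q_k},\]
where $q_k=(1-2z)(1+z)+z^{2k+1}$. Since $q_k-q_{k+1}=z^{2k+1}(1-z^2)$, Example \ref{ex: automaton} gives
\begin{equation}\label{eq: Phi}
\Phi=\sum_{k\geq0}z^{-k}(\Theta_{k+1}-\Theta_k)=z^2(1+z)^2\sum_{k\geq0}\frac{z^k}{q_kq_{k+1}}.
\end{equation}

\smallskip
\emph{Step 3: poles.} Let $\Omega$ be the open unit disc with the point $1/2$ removed. On compact subsets of $\Omega$ the $q_k$ converge uniformly to $(1-2z)(1+z)$, which has no zero there. So \eqref{eq: Phi} defines a meromorphic function on $\Omega$. The right side of \eqref{eq: W} equals $1$ at $z=0$, so $W$ also extends meromorphically to $\Omega$.

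The polynomial $q_0=1-2z^2$ has no root in $[1/2,3/5]$. For $k\geq1$ we have $q_k'<0$ on this interval and $q_k(1/2)>0>q_k(3/5)$. So $q_k$ has exactly one root $r_k$ there, and it is simple. As $q_{k+1}<q_k$ on the interval, $r_1>r_2>\cdots$. At $r=r_k$ only the terms of index $k-1$ and $k$ in the last sum of \eqref{eq: Phi} are singular. We have $q_{k-1}(r)=r^{2k-1}(1-r^2)$ and $q_{k+1}(r)=-r^{2k+1}(1-r^2)$. Therefore $\Phi$ has a simple pole at $r$, with residue
\[r^2(1+r)^2\,\frac{r^{-k}-r^{-k-1}}{(1-r^2)\,q_k'(r)}>0.\]
On $(r_{k+1},r_k)$ the function $\Phi$ is thus real and continuous, and it runs from $+\infty$ to $-\infty$. By \eqref{eq: W}, the function $1/W$ vanishes somewhere in each of these intervals. So $W$ has infinitely many poles in $\Omega$, and Lemma \ref{lem: poles} finishes the proof.
\end{proof}

We want to see the numbers $|A^n|$ in the growth of $G$, although we cannot count a single large ball of $G$. The following statement, which we call the cancellation theorem, makes this possible. It produces two word metrics whose balls differ only by two translated copies of $A^n$, one of them inverted.

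\begin{theorem}\label{thm: cancellation}
Let $t\in G$ be dominant with monoid $M$, let $A\subset M$ be finite and non-empty, and let $S_0$ be a generating set of $G$. There are generating sets $S_0\subset S\subset S'$ such that
\[|B_{S'}(n)|-|B_S(n)|=2\,|A^n|\qquad\text{for all }n\geq1.\]
\end{theorem}

Before proving it, we deduce the criterion stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
Apply Theorem \ref{thm: cancellation} to the set $A$ of Proposition \ref{prop: monoid}. The series $f_{S'}-f_S=2\sum_{n\geq1}|A^n|z^n$ is not D-finite, so $f_S$ and $f_{S'}$ cannot both be D-finite.
\end{proof}

The cancellation theorem rests on a fact about integers. The set $\{0,2,3\}$ has a gap at $1$. The gap persists when the set is added to itself any number of times, and it closes as soon as $\{-1,0,1\}$ is added.

\begin{proof}[Proof of Theorem \ref{thm: cancellation}]
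Let $\|\cdot\|$ and $C$ be as in Definition \ref{def: dominant}. Put
\[U_0=S_0\cup(AA^{-1}\cup A^{-1}A)\{t^j\mid |j|\leq3\},\qquad E=\{t^{-1},1,t\},\qquad U=EU_0E.\]
The set $U$ is finite and symmetric, and it contains $1$ and $S_0$. Let $\kappa=\max_{u\in U}\|u\|$ and $L=\max_{w\in A}\ell(w)$. Fix an integer
\[N>\max\{\kappa+3C+1,\ CL+3\}\]
and define
\begin{align*}
P&=A\,\{t^N,t^{N-2},t^{N-3}\}, & S&=U\cup P\cup P^{-1},\\
P'&=A\,\{t^N,t^{N-1},t^{N-2},t^{N-3}\}, & S'&=U\cup P'\cup P'^{-1}.
\end{align*}

Fix $n\geq1$. Since $1\in S$, the ball $B_S(n)$ is the union of the sets $X_1\cdots X_n$ over all sequences with $X_i\in\{U,P,P^{-1}\}$. Both $PP^{-1}$ and $P^{-1}P$ lie in $U\subset UU$. So it suffices to use the \emph{reduced} sequences, those in which $P$ and $P^{-1}$ are never adjacent. Let $O_n$ be the union over the reduced sequences in which $U$ occurs. The same discussion applies to $S'$, and defines $O_n'$. Thus
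\begin{equation}\label{eq: balls}
B_S(n)=O_n\cup P^n\cup P^{-n},\qquad B_{S'}(n)=O'_n\cup P'^{\,n}\cup P'^{-n}.
\end{equation}

\begin{claim}\label{claim: slow}
We have $O_n=O_n'$, and $\|g\|<nN-1-C$ for every $g\in O_n$.
\end{claim}

We first explain why this is enough. By induction, the sums of $n$ elements of $\{0,2,3\}$ are exactly the integers in $[0,3n]$ other than $1$. Since $t$ commutes with $A$, Lemma \ref{lem: basic} gives
\[P'^{\,n}=P^n\sqcup H_n,\qquad\text{where } H_n=A^n\,t^{nN-1}.\]
Each element of $P'^{\,2n}$ has the form $wt^k$ with $w\in M$ and $k>0$, so by the same lemma it is not the identity. Hence $P'^{\,n}$ and $P'^{-n}$ are disjoint. Next, $nN-1\geq CnL$, so every element of $H_n\cup H_n^{-1}$ satisfies $\|g\|\geq nN-1-C$. By the claim, none of them lies in $O_n$. Now \eqref{eq: balls} shows that
\[B_{S'}(n)=B_S(n)\sqcup H_n\sqcup H_n^{-1},\]
and $|H_n|=|A^n|$, as required.

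\smallskip
\emph{Proof of the claim.} Both $EP$ and $EP'$ are equal to $A\{t^{N-4},\dots,t^{N+1}\}$. The set $E$ is symmetric and commutes elementwise with $P'$, so $EP^{-1}=EP'^{-1}$ as well. Sliding $E$ along a product and changing one factor at a time, we get
\[P^{m}E=EP^{m}=EP'^{\,m}=P'^{\,m}E\qquad\text{for all }m\in\Z.\]
In a reduced sequence which contains $U$, every maximal run of factors $P'$, or of factors $P'^{-1}$, is adjacent to a factor $U=EU_0E$. We may therefore replace $P'$ by $P$, one run after another, without changing the product set. This proves $O_n=O'_n$.

An element of $P^m$, $m\geq 1$, has the form $wt^k$ with $C\ell(w)\leq CmL\leq k\leq mN$. So $\|g\|\leq mN+C$ for all $g\in P^m\cup P^{-m}$. Now let $g$ come from a reduced sequence with $j\geq1$ factors $U$. There are at most $j+1$ runs, of total length $n-j$. Thus
\[\|g\|\leq j\kappa+(n-j)N+(j+1)C\leq nN-j(N-\kappa-2C)<nN-1-C.\qedhere\]
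\end{proof}

The applications only require us to find dominant elements. The facts about mapping class groups used below are in \cite{FM}.

\begin{proof}[Proof of Theorem \ref{thm: mcg}]
By Theorem \ref{thm: criterion} and Lemma \ref{lem: basic}, it suffices to find a dominant element of $\Mod(\Sigma)$.

{\bf Case 1.} $g\geq2$. Choose disjoint one-holed tori $Y_1,Y_2\subset\Sigma$ containing no punctures. Let $\phi$ be the action of $\Mod(\Sigma)$ on the first homology of the closed surface. Write it in a symplectic basis whose first two vectors span $H_1(Y_1)$ and whose next two span $H_1(Y_2)$. Each matrix in $\mathrm{SL}_2(\Z)$ is the action on $H_1(Y_i)$ of a mapping class supported in $Y_i$, and this class fixes the other basis vectors. So we can choose $t$ supported in $Y_1$ and $a,b$ supported in $Y_2$ with the matrices of Lemma \ref{lem: matrices}. Classes with disjoint supports commute, so $t$ is dominant.

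{\bf Case 2.} $g=1$ and $n\geq2$. Let $t$ be the Dehn twist about a non-separating curve. The complement of the curve is a sphere with $n+2\geq4$ holes, so it contains two curves with geometric intersection number $2$. The twists about them generate a free group of rank two which commutes with $t$. Forgetting the punctures gives a map onto $\mathrm{SL}_2(\Z)$ which, in a suitable basis, takes $t^{2}$ or $t^{-2}$ to $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$. This matrix and its transpose form a basis of a free subgroup of finite index. So Lemma \ref{lem: virtual} applies.

{\bf Case 3.} $g=0$ and $n\geq5$. Let $t$ be the twist about a curve enclosing exactly two punctures. The other side contains at least three punctures, so as before $t$ commutes with a free group of rank two. Forget all punctures but two on each side. This maps the pure mapping class group, which has finite index, onto that of the four-punctured sphere. The latter is free, and the image of $t$ belongs to a basis. Again Lemma \ref{lem: virtual} applies.
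\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: examples}]
Example \ref{ex: homomorphism} covers $F_2\times\Z$. It also covers Thompson's group $F$. There we let $\chi$ be the base $2$ logarithm of the slope at $0$, and take $t$ supported in $[0,\frac12]$ with $\chi(t)=1$. For $a,b$ we take the standard generators of the copy of $F$ supported in $[\frac12,1]$, which freely generate a free monoid \cite[\S4]{CFP}.

In $B_m$, the full twist is central and has non-zero exponent sum, and there is a non-abelian free subgroup. So Lemma \ref{lem: virtual} applies. Lemma \ref{lem: matrices} applies directly to $\mathrm{SL}_m(\Z)$ and $\mathrm{Sp}_{2m}(\Z)$. For $\mathrm{Aut}(F_m)$ and $\mathrm{Out}(F_m)$, apply it to the action on the abelianization of $F_m=\langle x_1,\dots,x_m\rangle$. Here $t$ is an automorphism of $\langle x_1,x_2\rangle$ and $a,b$ are automorphisms of $\langle x_3,x_4\rangle$, each extended by the identity on the other generators.
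\end{proof}

\section{Virtually abelian cusps keep the growth rational}\label{sec: rel hyp}

In this section $G$ is hyperbolic relative to a finite collection of virtually abelian subgroups, and $S$ is an arbitrary generating set. A \emph{peripheral coset} is a left coset of one of these subgroups. Geodesics are edge paths in $\cay(G,S)$, the word metric is $d$, and $B(v,r)$ and $\cN_r(Q)$ denote closed balls and neighborhoods in the vertex set $G$.

\begin{definition}[transitional]
Fix integers $\epsilon,\rho\geq1$. A vertex $v$ of a geodesic is \emph{inner} if it is at distance at least $\rho$ from both endpoints. An inner vertex $v$ is \emph{transitional} if there is no peripheral coset $Q$ such that $\cN_\epsilon(Q)$ contains all vertices of the subsegment of length $2\rho$ centered at $v$.
\end{definition}

Whether an inner vertex is transitional depends only on the word labeling this subsegment. The next lemma collects what we need about relative hyperbolicity.

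\begin{lemma}\label{lem: transition}
There are $\epsilon,\rho$ and an integer $K\geq1$ such that the following hold.
\begin{enumerate}
\item A transitional vertex of one side of a geodesic triangle is within $K$ of a vertex of one of the other two sides.
\item Any string of consecutive inner, non-transitional vertices of a geodesic lies in $\cN_\epsilon(Q)$ for a single peripheral coset $Q$.
\item For every $r$ there is $r'$ such that, for all peripheral cosets $Q\neq Q'$, the set $\cN_r(Q)\cap\cN_r(Q')$ has diameter at most $r'$, and geodesics with endpoints in $\cN_r(Q)$ have all their vertices in $\cN_{r'}(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (3) is \cite[Theorem 4.1 and Lemma 4.15]{DrS}. It implies (2) once $\rho$ is large in terms of $\epsilon$, because the subsegments centered at adjacent vertices overlap in length $2\rho-1$.

By \cite[Lemma 8.10 and Proposition 8.13]{Hruska}, there are $\epsilon$ and $L$ such that every geodesic has a set of \emph{transition points} with two properties. Each component of its complement lies in the $\epsilon$-neighborhood of one peripheral coset, and the set is within Hausdorff distance $L$ of the vertex set of any relative geodesic with the same endpoints. By the first property, a transitional vertex is within $\rho$ of a transition point. By \cite[Theorem 3.26]{Osin}, there is $\nu$ such that each vertex on a side of a relative geodesic triangle is within $d$-distance $\nu$ of a vertex on another side. So (1) holds for any $K\geq\rho+2L+\nu+1$.
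\end{proof}

We fix these constants and put $R=2K+\rho$.

\begin{lemma}\label{lem: gate}
Let $v$ be a transitional vertex of a geodesic from $1$ to $g$, with $d(v,g)\geq R$.
\begin{enumerate}
\item On any geodesic from $1$ to $g$, the vertex at distance $|v|$ from $1$ is within $2K$ of $v$.
\item If $d(g,x)\leq R$, then every geodesic from $1$ to $x$ meets $B(v,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Lemma \ref{lem: transition} applied to a degenerate triangle gives a vertex $y$ of the geodesic with $d(v,y)\leq K$. The vertex in question is within $K$ of $y$. For (2), there is a vertex $y$ with $d(v,y)\leq K$ on the given geodesic $[1,x]$ or on a geodesic $[g,x]$. In the first case we are done. In the second, $d(g,y)\geq K$, so $d(y,x)\leq R-K$ and $x$ itself lies in $B(v,R)$.
\end{proof}

\begin{definition}[local type]
The \emph{local type} of $v\in G$ is the function $\tau_v\colon B(1,R)\to\Z$ given by $\tau_v(h)=|vh|-|v|$. Its values lie in $[-R,R]$, so there are finitely many local types.
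\end{definition}

\begin{definition}[stops and parents]
A \emph{stop} of $g$ is a vertex $v$ with $d(v,g)\geq R$ which is transitional on some geodesic from $1$ to $g$. The \emph{parents} of $g$ are its stops closest to $g$, and $\Par(g)$ is the set of parents. By Lemma \ref{lem: gate}(1), $|\Par(g)|\leq|B(1,2K)|$.
\end{definition}

The following is the analogue of the cone types theorem of \cite{EZ}. The local type of $v$ need not determine all geodesic continuations past $v$, but it determines those for which $v$ is a stop.

\begin{theorem}\label{thm: types}
Suppose that $\tau_v=\tau_{v'}$ and $v\in\Par(vu)$. Then
\[v'\in\Par(v'u),\qquad \tau_{v'u}=\tau_{vu},\qquad |\Par(v'u)|=|\Par(vu)|.\]
\end{theorem}

We postpone its proof and first derive Theorem \ref{thm: rel hyp}. The passage from a parent to its child runs along a single peripheral coset, where we can count using Presburger arithmetic, the first order theory of $(\Z,+,<)$. We use two facts about it. By Parikh's theorem \cite{Parikh}, the set of letter count vectors of a regular language is definable. Also, if $D\subset\Z^e\times\mathbb N$ is definable and its fibers $D_n$ over $\mathbb N$ are finite, then $\sum|D_n|z^n$ is rational \cite{Woods}.

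\begin{lemma}\label{lem: presburger}
Fix $v\in G$, a local type $\tau$ and an integer $m\geq 1$. Let $T$ be either of the sets
\[\{g\mid \tau_g=\tau,\ g\text{ has no stop}\},\qquad\{g\mid\tau_g=\tau,\ v\in\Par(g),\ |\Par(g)|=m\}.\]
Then $\sum_{g\in T}z^{|g|}$ is rational.
\end{lemma}

\begin{proof}
Suppose $v\in\Par(g)$ and $d(v,g)>R$, and take a geodesic from $1$ to $g$ on which $v$ is transitional. Its vertices which come after $v$ and are at least $R$ from $g$ are inner. They are not transitional, since they would otherwise be closer stops. By Lemma \ref{lem: transition}(2), $g\in\cN_{R+\epsilon}(Q)$ for a peripheral coset $Q$ with $d(v,Q)\leq\epsilon+1$. Likewise, if $g$ has no stop and $|g|\geq R+\rho$, then $g\in\cN_{R+\epsilon}(Q)$ for some $Q$ with $d(1,Q)\leq\epsilon+\rho$.

Up to a finite set, then, $T$ is covered by finitely many sets $\cN_{R+\epsilon}(Q)$. These have finite pairwise intersections, so it suffices to treat $T\cap\cN_{R+\epsilon}(Q)$ for one $Q$.

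Choose $r\geq2R+\epsilon$ with $1,v\in\cN_r(Q)$, and let $Y$ be the subgraph spanned by $\cN_{r'}(Q)$. It contains every geodesic between points of $\cN_r(Q)$. The stabilizer of $Q$ is finitely generated and virtually abelian, so it has a finite index subgroup $\Z^e$. This subgroup acts freely on the vertices of $Y$ with finitely many orbits, and we identify the vertex set with $\Z^e\times\{1,\dots,k\}$.

Paths in $Y$ correspond to paths in the finite quotient graph. The length and the $\Z^e$-displacement of such a path are linear functions of its edge counts. By Parikh's theorem, the relation ``there is a path of length $n$ from $x$ to $y$ in $Y$'' is definable, and hence so is the path metric $d_Y$. For fixed $h\in G$, the relation $y=xh$ on $Y$ is a finite union of $\Z^e$-orbits of pairs, so it is definable too. The same goes for the $\Z^e$-invariant subset $\cN_{R+\epsilon}(Q)$.

Let $g\in\cN_{R+\epsilon}(Q)$. Then $|gh|=d_Y(1,gh)$ for $h\in B(1,R)$, so the condition $\tau_g=\tau$ is definable. A vertex $w$ is a stop of $g$ if and only if $w\in Y$, $d_Y(w,g)\geq R$, and there is a path $y_{-\rho},\dots,y_\rho$ in $Y$ with $y_0=w$ such that
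\[d_Y(1,y_{-\rho})+2\rho+d_Y(y_\rho,g)=d_Y(1,g)\]
and whose label is one of the finitely many words that make the midpoint transitional. This is a first order condition on $(w,g)$. Therefore so are the conditions that $g$ has no stop, that $v\in\Par(g)$, and that $|\Par(g)|=m$. Hence $\{(g,|g|)\mid g\in T\cap\cN_{R+\epsilon}(Q)\}$ is definable, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rel hyp}]
As in \cite{NS}, we share each element equally among its parents. For a local type $\tau$, let $f_\tau$ be the sum of $z^{|g|}$ over the elements of type $\tau$, and let $e_\tau$ be the same sum over those which have no stop. For local types $\sigma,\tau$, choose $v$ of type $\sigma$ and put
\[\Lambda_{\sigma\tau}=\sum_{\substack{u\,:\ v\in\Par(vu)\\ \tau_{vu}=\tau}}\frac{z^{|u|}}{|\Par(vu)|}.\]
By Theorem \ref{thm: types}, this does not depend on the choice of $v$. Every $u$ in the sum has $|vu|=|v|+|u|$, and the number of parents is bounded. So Lemma \ref{lem: presburger} shows that $e_\tau$ and $\Lambda_{\sigma\tau}$ are rational. Summing over all pairs $(v,g)$ with $v\in\Par(g)$ gives
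\[f_\tau=e_\tau+\sum_\sigma f_\sigma\Lambda_{\sigma\tau}.\]
The finite matrix $\Lambda$ vanishes at $z=0$, so $I-\Lambda$ is invertible over $\mathbb Q(z)$. Thus each $f_\tau$ is rational, and so is $f_S=(1-z)^{-1}\sum_\tau f_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: types}]
Put $g=vu$ and $s=v'v^{-1}$. Left multiplication by $s$ is a label preserving isometry with $sv=v'$ and $sg=v'u$. The equality of local types says that
\begin{equation}\label{eq: local}
|sy|-|v'|=|y|-|v|\qquad\text{for all }y\in B(v,R).
\end{equation}
If a geodesic from $1$ to $x$ meets $B(v,R)$ at $y$, then $|sx|\leq|sy|+d(y,x)$, and \eqref{eq: local} gives
\begin{equation}\label{eq: transplant}
|sx|-|v'|\leq|x|-|v|.
\end{equation}
Symmetrically, the reverse inequality holds if a geodesic from $1$ to $sx$ meets $B(v',R)$.

First we show that $v'$ is a stop of $sg$. Let $\gamma$ be a geodesic from $1$ to $g$ on which $v$ is transitional. For $-\rho\leq j\leq|u|$, let $x_j$ be its vertex with $|x_j|=|v|+j$. By \eqref{eq: local}, $|sx_j|=|v'|+j$ for $j\leq R$. Let $\gamma'$ be a geodesic from $1$ to $sx_{-\rho}$, followed by the translate under $s$ of the part of $\gamma$ after $x_{-\rho}$.

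Suppose inductively that $|sx_j|=|v'|+j$, where $R\leq j<|u|$. Then $\gamma'$ is geodesic as far as $sx_j$, and $v'$ is transitional on this geodesic. By Lemma \ref{lem: gate}(2), geodesics from $1$ to $sx_{j+1}$ meet $B(v',R)$. The reverse of \eqref{eq: transplant} gives $|sx_{j+1}|\geq|v'|+j+1$, so equality holds. Hence $\gamma'$ is a geodesic, and $v'$ is a stop of $sg$.

Lemma \ref{lem: gate}(2) now applies to both $(v,g)$ and $(v',sg)$. So \eqref{eq: transplant} is an equality for every $x\in B(g,R)$, and it follows that $\tau_{sg}=\tau_g$.

Finally, let $w$ be any stop of $g$ with $d(w,g)\leq|u|$, and let $\beta$ be a geodesic from $1$ to $g$ on which $w$ is transitional. Let $y$ be the vertex of $\beta$ with $|y|=|v|-\rho$. By Lemma \ref{lem: gate}(1), $d(y,v)\leq2K+\rho=R$, so $|sy|=|v'|-\rho$. A geodesic from $1$ to $sy$, followed by the translate of the part of $\beta$ after $y$, has length $|v'|+|u|=|sg|$. It is therefore a geodesic. Since $|w|\geq|v|$, it contains the translate of the subsegment of length $2\rho$ centered at $w$. So $sw$ is a stop of $sg$.

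The last paragraph used only that $v$ and $v'$ are stops, so it also applies with their roles exchanged. Thus $s$ maps the stops of $g$ within distance $|u|$ of $g$ bijectively to the stops of $sg$ within distance $|u|$ of $sg$. We conclude that $\Par(sg)=s\Par(g)$.
\end{proof}

We can now combine Theorems \ref{thm: criterion} and \ref{thm: rel hyp}.

\begin{proof}[Proof of Corollary \ref{cor: classification}]
Let $G$ be an Artin group. Every subset of the standard generators generates the corresponding Artin group \cite{vdL}. If two generators $x,y$ satisfy a braid relation of length $m\geq3$, then $\langle x,y\rangle$ contains a non-abelian free group and has the central element $t=(xy)^m$. If two generators satisfy no relation and both commute with a third generator $t$, then again $t$ commutes with a non-abelian free group. In either case $G$ contains $F_2\times\Z$, and Lemma \ref{lem: virtual} applies to the exponent sum. If neither case occurs, $G$ is a free product of free abelian groups. It then contains no $F_2\times\Z$, and Theorem \ref{thm: rel hyp} applies.

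Now let $G$ be a Coxeter group or a compact special group. It has a finite index subgroup which embeds in a finitely generated right-angled Artin group; for Coxeter groups this is \cite{HW}. By \cite{Minasyan}, every cyclic subgroup of such a group is a retract of a finite index subgroup. So if $G$ contains $F_2\times\Z$, Lemma \ref{lem: virtual} and Theorem \ref{thm: criterion} apply.

Suppose that $G$ contains no $F_2\times\Z$. If $G$ is compact special, then it is hyperbolic relative to abelian subgroups by a theorem of Genevois \cite{Genevois}. For a Coxeter group, Caprace \cite[Corollary D]{Caprace} shows that $G$ is hyperbolic relative to virtually abelian subgroups provided that any two commuting infinite standard parabolic subgroups generate a virtually abelian group. This condition holds here, because an infinite Coxeter group contains $\Z$, and one which is not virtually abelian contains $F_2$ \cite{MV}. In both cases Theorem \ref{thm: rel hyp} applies.
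\end{proof}

\begin{remark}
For the generating sets of Theorem \ref{thm: mcg}, no regular language of geodesics represents every element exactly once, since such a language would have a rational generating function. The regularity proved in \cite{EZ} for contracting geodesics and arbitrary generators therefore cannot be extended to a geodesic normal form on the whole mapping class group. On the other hand, Theorem \ref{thm: rel hyp} does not assert that the geodesics form a regular language. That already fails for Cannon's virtually abelian example \cite{NS}, which is why the peripheral parts of a geodesic are counted arithmetically in Lemma \ref{lem: presburger}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} Y. Antol\'in and L. Ciobanu, \emph{Finite generating sets of relatively hyperbolic groups and applications to geodesic languages}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{Benson} M. Benson, \emph{Growth series of finite extensions of $\Z^n$ are rational}, Invent. Math. 73 (1983).

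\bibitem{Cannon} J. W. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984).

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem{Caprace} P.-E. Caprace, \emph{Buildings with isolated subspaces and relatively hyperbolic Coxeter groups}, Innov. Incidence Geom. 10 (2009); erratum, 14 (2015).

\bibitem{Charney} R. Charney, \emph{Geodesic automation and growth functions for Artin groups of finite type}, Math. Ann. 301 (1995).

\bibitem{CRSZ} M. Cordes, J. Russell, D. Spriano and A. Zalloum, \emph{Regularity of Morse geodesics and growth of stable subgroups}, J. Topol. 15 (2022).

\bibitem{DrS} C. Dru\c{t}u and M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem{DS} M. Duchin and M. Shapiro, \emph{The Heisenberg group is pan-rational}, Adv. Math. 346 (2019).

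\bibitem{EZ} J. Eike and A. Zalloum, \emph{Regular languages for contracting geodesics}, arXiv preprint (2018).

\bibitem{Farb} B. Farb, \emph{Some problems on mapping class groups and moduli space}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74 (2006).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Flajolet} P. Flajolet, \emph{Analytic models and ambiguity of context-free languages}, Theoret. Comput. Sci. 49 (1987).

\bibitem{GP} S. Garrabrant and I. Pak, \emph{Pattern avoidance is not P-recursive}, arXiv:1505.06508.

\bibitem{Genevois} A. Genevois, \emph{Negative curvature in graph braid groups}, Internat. J. Algebra Comput. 31 (2021).

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. 224 (2010).

\bibitem{Hruska} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

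\bibitem{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem{MV} G. A. Margulis and E. B. Vinberg, \emph{Some linear groups virtually having a free quotient}, J. Lie Theory 10 (2000).

\bibitem{Minasyan} A. Minasyan, \emph{Virtual retraction properties in groups}, Int. Math. Res. Not. (2021).

\bibitem{Mosher} L. Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. 142 (1995).

\bibitem{NS} W. D. Neumann and M. Shapiro, \emph{Automatic structures, rational growth, and geometrically finite hyperbolic groups}, Invent. Math. 120 (1995).

\bibitem{Osin} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{Parikh} R. J. Parikh, \emph{On context-free languages}, J. ACM 13 (1966).

\bibitem{Stanley} R. P. Stanley, \emph{Differentiably finite power series}, European J. Combin. 1 (1980).

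\bibitem{Stoll} M. Stoll, \emph{Rational and transcendental growth series for the higher Heisenberg groups}, Invent. Math. 126 (1996).

\bibitem{Woods} K. Woods, \emph{Presburger arithmetic, rational generating functions, and quasi-polynomials}, J. Symb. Log. 80 (2015).

\end{thebibliography}

\end{document}
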